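# Cocycle rigidity without smallness for higher-rank abelian Anosov actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove smooth cocycle rigidity over higher-rank abelian Anosov actions on nilmanifolds and over Weyl chamber flows. The cocycles are arbitrary $C^\infty$ cocycles with values in any Lie group with finitely many components. No smallness, bunching or periodic-data assumption is made. The main step shows that every measurable invariant section of a smooth linear extension of such an action is smooth.

## 1. Introduction

Throughout, smooth means $C^\infty$. A *cocycle* over an action of a group $\Sigma$ on $X$, with values in a Lie group $H$, is a map $\beta:\Sigma\times X\to H$ with $\beta(ab,x)=\beta(a,bx)\beta(b,x)$. The cocycle rigidity problem asks whether, over a higher-rank abelian Anosov action, every smooth cocycle has the form $T(ax)\rho(a)T(x)^{-1}$, with $\rho$ a homomorphism, up to obstructions coming from the fundamental group.

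### Known results

- Katok and Spatzier [KS1] proved this for $H=\mathbb R^l$ over the standard actions.
- Katok, Niţică and Török [KNT] treated linear groups $H$, for cocycles *close to the identity* over totally non-symplectic (TNS) actions. These are actions without negatively proportional Lyapunov exponents.
- Niţică and Török [NT] treated *compact* $H$ over TNS actions. Their examples show that one may have to pass to a finite cover.
- Katok and Niţică [KN], using a method of Damjanović and Katok, treated cocycles *close to the identity* over the Cartan actions on $SL(n,\mathbb R)/\Gamma$ and $SL(n,\mathbb C)/\Gamma$.
- Damjanović and Xu [DX] replaced smallness by *bunching*, for diffeomorphism-valued cocycles over resonance-free TNS actions on infranilmanifolds. They reduce the cocycle to a constant on the universal cover. If it is trivial at a fixed point, they show that it is a coboundary on a finite cover.

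In each of the non-abelian results, the hyperbolicity of the base dominates the growth of the cocycle, so that holonomies exist. To my knowledge, the problem without domination was open even for $SL(2,\mathbb R)$-valued cocycles over Cartan actions of $\mathbb Z^2$ on $\mathbb T^3$. We solve it for smooth cocycles with values in Lie groups. We make no claim about Hölder cocycles or infinite-dimensional groups.

### Setting

Let $G$ be a connected, simply connected Lie group, $\Gamma$ a cocompact lattice, and $m$ the Haar probability measure on $X=G/\Gamma$. Let $A=\mathbb Z^k$ act on $X$ by affine maps:
$$a(gx)=\Phi_a(g)\,a(x),\qquad \Phi_a\in\operatorname{Aut}(G).$$
Write $\mathfrak g=\bigoplus_\chi\mathfrak g_\chi$, where the *weights* $\chi$ are linear functionals on $\mathbb R^k$ and all eigenvalues of $\Phi_a$ on $\mathfrak g_\chi$ have modulus $e^{\chi(a)}$. Then $[\mathfrak g_\chi,\mathfrak g_{\chi'}]\subset\mathfrak g_{\chi+\chi'}$. Put $\mathfrak c=\mathfrak g_0$. We assume:

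**(H1)** $\mathfrak c\neq\mathfrak g$, and every $\Phi_a$ is the identity on $\mathfrak c$.

**(H2)** For each weight $\chi\ne0$, the group generated by the sets $\exp\mathfrak g_{\chi'}$ with $\chi'\notin\mathbb R\chi$ acts ergodically on $X$.

Let $C$ be the simply connected group with Lie algebra $\mathfrak c$. It acts on $X$ by translations, which commute with $A$. Our acting group is $\Sigma=A\times C$, and we define $\Phi_a$ for all $a\in\Sigma$ by the same formula.

We check in §2 that the following two classes satisfy (H1) and (H2).

**(N)** $G$ is nilpotent, and $A$ acts by automorphisms, contains an Anosov element, and has no rank-one factor. The last condition means that $A$ does not act through a virtually cyclic group on any nontrivial quotient torus. Here $\Sigma=A$.

**(W)** $G$ is semisimple, without compact factors, of real rank $k\ge2$, and $\Gamma$ is irreducible. The group $A$ is a lattice in a maximal split Cartan subgroup $\exp\mathfrak a$, and $\mathfrak c=\mathfrak m\oplus\mathfrak a$ is the centralizer of $\mathfrak a$. Here $\Sigma$ acts through $C$. If $G$ is split, this is the Cartan action of $\mathbb R^k$. In general, cocycles over the Weyl chamber flow on $M\backslash G/\Gamma$ pull back to cocycles over $C$.

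### Results

Let $H$ be any Lie group with finitely many components, for example $GL(n,\mathbb R)$. We say that there are *no opposite weights* if $\chi+\chi'\neq0$ for all nonzero weights $\chi,\chi'$. Every TNS action has this property.

**Theorem A.**

1. *In case (N), let $x_0=e\Gamma$. For every smooth cocycle $\beta:A\times X\to H$ there is a smooth map $T:G\to H$ with*
$$\beta(a,g\Gamma)=T(\Phi_ag)\,\beta(a,x_0)\,T(g)^{-1}.$$
*If there are no opposite weights, then $T$ can be chosen to descend to $G/\Gamma'$ for an $A$-invariant subgroup $\Gamma'\subset\Gamma$ of finite index. Thus $\beta$ is smoothly cohomologous to a constant on a finite cover.*

2. *In case (W), for every smooth cocycle $\beta:C\times X\to H$ there are homomorphisms $\rho:C\to H$ and $\mu:\Gamma\to H$ with commuting images, and a smooth map $T:G\to H$, such that*
$$\beta(a,g\Gamma)=T(ag)\,\rho(a)\,T(g)^{-1},\qquad T(g\gamma)=T(g)\mu(\gamma).$$

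By Rodriguez Hertz and Wang [RW], a smooth $\mathbb Z^k$-action on an infranilmanifold is smoothly conjugate to an affine action if it has an Anosov element and its linearization has no rank-one factor. So part 1 applies to all such actions, after passing to a finite-index subgroup and a finite cover.

An *extension* is a smooth vector bundle or principal bundle over $X$, with a smooth action of $\Sigma$ by bundle automorphisms covering the given action.

**Theorem B.** *Assume (H1) and (H2). Every principal $H$-extension $P$ has a smooth invariant connection.*

*Moreover, there are a connected Lie group $\widehat G$, a surjection $\widehat G\to G$, and an action of $\widehat G$ on $P$ by bundle automorphisms that covers the action of $G$ and is normalized by $\Sigma$. Thus $P$ is a homogeneous space of $\widehat G\times H$ on which $\Sigma$ acts affinely.*

*If there are no opposite weights, or in case (W), one can take $\widehat G=G$.*

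One cannot always take $\widehat G=G$. An action by symplectic toral automorphisms lifts to a Heisenberg nilmanifold, and this circle bundle has no flat connection.

**Theorem C.** *Assume (H1) and (H2). Every measurable $\Sigma$-invariant section of a vector bundle extension agrees almost everywhere with a smooth section.*

In particular, Oseledets splittings for $m$ are smooth, and measurable conjugacies between vector bundle extensions are smooth. In rank one, measurable conjugacies need not be continuous [PW], and positive results require growth hypotheses; see for example [Bu].

### Method

Our argument resembles in outline that of Sadovskaya [S]. She uses slow growth to build holonomies as limits of pull-backs. She then shows that a measurable invariant object is compatible with them almost everywhere, and obtains global regularity from the local product structure.

Our cocycles need not grow slowly, so we put the growth condition on *sections along a stable leaf*. A similar pull-back limit gives a finite-dimensional space of "slow" sections, which replaces the holonomy (§3). Invariant sections have polynomial coefficients with respect to these (§4). This gives smoothness along almost every leaf, but no uniform bounds. The decisive point is that at scale $\delta$, on most leaves, all derivatives are $O(\delta^{-b})$ with $b$ *independent of the order of the derivative*. That forces smoothness everywhere (§5).

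Section 3 is a linear relative of non-stationary normal forms [GK]. Section 4 borrows finite-dimensional spaces of sections from Margulis's proof of superrigidity [M], and recurrence along Weyl chamber walls from [KS2]. Section 5 uses polynomial approximation in the manner of Campanato and Journé [J]. Lee and Maldonado [LM] use invariant connections to classify Anosov actions of higher-rank lattices; they rely on cocycle superrigidity, which is not available for abelian groups.

## 2. Preliminaries

### The examples

Condition (H1) is clear in both cases. For (H2), the subalgebra $\mathfrak l$ generated by the $\mathfrak g_{\chi'}$ with $\chi'\notin\mathbb R\chi$ is an ideal, since the other weight spaces normalize the span of these generators.

In case (W), $\mathfrak l\ne0$, and (H2) follows from Moore's ergodicity theorem.

In case (N), suppose the image of $\mathfrak l$ in the torus $G/[G,G]\Gamma$ is not dense. Divide by its closure, and then by a maximal proper invariant subtorus. We obtain a nontrivial torus with an irreducible action whose weights all lie in $\mathbb R\chi$. There $A$ acts by units of a number field whose logarithmic embeddings lie on a line. Such units form a virtually cyclic group, which is excluded. So the image is dense, and some one-parameter subgroup tangent to $\mathfrak l$ is ergodic on $G/[G,G]\Gamma$. By Green's theorem [AGH], it is ergodic on $X$.

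### A generic element

Fix $f\in A$ such that $\chi(f)\ne0$ for all nonzero weights, and $(\chi+\chi')(f)\ne0$ whenever $\chi+\chi'\neq0$. Put
$$\mathfrak s=\bigoplus_{\chi(f)<0}\mathfrak g_\chi,\qquad \mathfrak s^+=\bigoplus_{\chi(f)>0}\mathfrak g_\chi .$$
Let $S$ and $S^+$ be the corresponding simply connected nilpotent groups, acting on $X$ through $G$. We identify them with their Lie algebras. The group laws are then polynomial, and Haar measure is Lebesgue measure.

Choose Euclidean norms such that $\varphi=\Phi_f|_{\mathfrak s}$ and $\Phi_f^{-1}|_{\mathfrak s^+}$ have norm at most $\theta<1$. Let $B_R\subset S$ and $B_R^+\subset S^+$ be the balls of radius $R$ about the identity. Write $\|\cdot\|_{q,R}$ for the $C^q$ norm on $B_R$.

**Lemma 2.1 (Mautner).** *Let $F\in L^2(X)$, $g\in G$ and $a_n\in A$. If $F\circ a_n\to F$ in $L^2$ and $\Phi_{a_n}(g)\to e$, then $F\circ g=F$.*

*Proof.* The maps $a_n$ preserve $m$, so
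$$\|F\circ g-F\|\le 2\|F\circ a_n-F\|+\|F\circ\Phi_{a_n}(g)-F\|\to0.\qquad\square$$

Taking $a_n=f^{\pm n}$ and using (H2), we see that $f$ is ergodic.

For a continuous linear extension $E$ of $f$, let $E=\bigoplus_{t\in\mathbb R}E_t$ be the Oseledets splitting for $m$. For almost every $x$, the space $E_t(x)$ consists of the vectors satisfying $|f^nv|\le e^{nt+o(|n|)}$ as $n\to\pm\infty$. This gives:

**(O)** Continuous equivariant linear bundle maps preserve exponents, and multilinear ones add them. In particular, $E\mapsto E_t$ preserves exact sequences.

## 3. Slow sections

Let $E$ be a vector bundle extension. Embed it smoothly in $X\times\mathbb R^N$, and let $\pi(x)$ be the orthogonal projection onto $E_x$. The matrices $M(a,x)=a\circ\pi(x)$ are smooth and satisfy the cocycle identity.

A *leaf section at $x$* is a smooth map $\sigma:S\to\mathbb R^N$ with $\sigma(s)\in E_{sx}$. For $a\in A$ and $h\in S$, define leaf sections at $ax$ and at $hx$ by
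$$(a\sigma)(\Phi_as)=M(a,sx)\sigma(s),\qquad \sigma^h(s)=\sigma(sh).$$

Let $K\ge 2\sup_x\|M(f^{\pm1},x)\|$. For all $q$ and $R$ there is a constant $c_{q,R}$ such that, for all $x$, $\sigma$ and $n\geq 0$,
$$\|\sigma\|_{q,R}\le c_{q,R}K^n\,\|(f^n\sigma)\circ\varphi^n\|_{q,R}\le c_{q,R}K^n\,\|f^n\sigma\|_{q,R}.\tag{3.1}$$
Indeed,
$$\sigma(s)=M(f^{-1},\varphi(s)fx)\cdots M(f^{-1},\varphi^n(s)f^nx)\,(f^n\sigma)(\varphi^ns).$$
Since $\varphi$ is a contraction, each matrix factor has uniformly bounded derivatives of any given order on $B_R$. A derivative of order at most $q$ falls on at most $q$ factors. So the matrix product has $C^q$ norm $O((n+1)^q(K/2)^n)=O(K^n)$. **The number $K$ does not depend on $q$.**

Fix $r$ with $K^2\theta^{r+1}<1$. Let $J$ be the vector bundle whose fiber $J_x$ consists of the $r$-jets at $e$ of leaf sections at $x$. It is a continuous linear extension of $f$. Increasing $K$ slightly, we may also assume that $\log K$ is not a Lyapunov exponent of $J$.

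Define the space of *slow sections* at $x$ by
$$V_x=\Big\{\sigma:\ \sup_{n\ge0}K^{-n}\|f^n\sigma\|_{q,R}<\infty\ \text{ for all }q,R\Big\}.$$

**Lemma 3.1.** *The spaces $V_x$ are finite-dimensional. They satisfy $aV_x=V_{ax}$ and $(V_x)^h=V_{hx}$ for $a\in A$ and $h\in S$, and they have bases depending measurably on $x$. For almost every $x$, the evaluation map $V_x\to E_{sx}$ is onto for every $s\in S$.*

*Proof.* The two identities follow from $f^n(a\sigma)=a(f^n\sigma)$ and $f^n(\sigma^h)=(f^n\sigma)^{\varphi^nh}$.

If a leaf section $\omega$ has zero $r$-jet, Taylor's formula gives
$$\|\omega\circ\varphi^l\|_{q,R}\le c\,\theta^{(r+1)l}\|\omega\|_{q+r+1,R}.$$
By (3.1),
$$\|f^{-l}\omega\|_{q,R}\le c\,(K\theta^{r+1})^l\,\|\omega\|_{q+r+1,R}.\tag{3.2}$$

We claim that taking the $r$-jet is an isomorphism from $V_x$ onto
$$J_x'=\{j\in J_x:\ \sup_{n\ge0} K^{-n}|f^nj|<\infty\}.$$
If $\sigma\in V_x$ has zero jet, apply (3.2) to $\omega=f^l\sigma$ and let $l\to\infty$. This gives $\sigma=0$.

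Conversely, let $j\in J'_x$. Let $p_n$ be the Taylor polynomial representing $f^nj$, and put $\sigma_n(s)=\pi(sf^nx)p_n(s)$. This is a leaf section at $f^nx$ with jet $f^nj$. Hence $\omega_n=f^{-1}\sigma_{n+1}-\sigma_n$ has zero jet. Both $\sigma_n$ and $\omega_n$ are $O(K^n)$ in every norm $\|\cdot\|_{q,R}$. By (3.2), the limit
$$\sigma=\lim_{n\to\infty} f^{-n}\sigma_n=\sigma_0+\sum_{n\geq0}f^{-n}\omega_n$$
exists in $C^\infty$ and has jet $j$. It is slow because
$$\|f^n\sigma\|_{q,R}=\Big\|\sigma_n+\sum_{l\ge0}f^{-l}\omega_{n+l}\Big\|_{q,R}\le cK^n\sum_{l\ge0}(K^2\theta^{r+1})^l .$$
This proves the claim.

Almost everywhere, $J'_x$ is a sum of Oseledets spaces, and the limit above is measurable in $(x,j)$. So $V_x$ has a measurable basis.

The evaluation $J\to E$ is onto, and all exponents of $E$ are less than $\log K$. By (O), the map $V_x\to E_x$ is onto for almost every $x$. Let $R(x)$ be the supremum of the radii $R$ such that $V_x\to E_{sx}$ is onto for all $s\in B_R$. Then $R(x)>0$ almost everywhere, and equivariance gives $R(fx)\le\theta R(x)$. By Poincaré recurrence, $R(x)=\infty$ almost everywhere. $\square$

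## 4. Smoothness along almost every leaf

Let $u$ be a measurable invariant section of $E$, which we may take to be Borel. Replace $u(x)$ by the essential value of $a\mapsto a^{-1}u(ax)$ when this function on $\Sigma$ is essentially constant, and by $0$ otherwise. This changes $u$ only on a null set. Now $u(ax)=au(x)$ holds for *all* $a\in\Sigma$ and $x\in X$.

**Proposition 4.1.** *For almost every $x$, the map $s\mapsto u(sx)$ agrees almost everywhere on $S$ with a smooth map. The same holds for $S^+$.*

*Proof.* It suffices to treat $S$, since $f$ can be replaced by $f^{-1}$. Let $V_x$ be the space of slow sections of the dual extension $E^*$, and put
$$U_x=\{\,s\mapsto\langle\sigma(s),u(sx)\rangle:\ \sigma\in V_x\}.$$
These finite-dimensional spaces of Borel functions on $S$ satisfy
$$U_{ax}=U_x\circ\Phi_a^{-1},\qquad U_{hx}=\{g(\,\cdot\,h):g\in U_x\}\qquad(a\in A,\ h\in S).\tag{4.1}$$
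By the last assertion of Lemma 3.1, it suffices to show that, for almost every $x$, each $g\in U_x$ agrees almost everywhere with a polynomial.

Refine the lower central series to a chain of connected $A$-invariant normal subgroups
$$\{e\}=S_0\subset S_1\subset\dots\subset S_p=S$$
such that each $S_j/S_{j-1}$ is a vector group on which $A$ acts irreducibly. We prove the following by induction on $j$.

$(*)_j$ *There is $\ell$ such that, for almost every $x$, the restriction of each $g\in U_x$ to $S_j$ agrees almost everywhere on $S_j$ with a polynomial of degree at most $\ell$.*

The case $j=0$ is trivial. Assume $(*)_{j-1}$, and put $Q=S_j/S_{j-1}$. Then $Q$ is $\mathbb R$ or $\mathbb C$, and each $a\in A$ acts on it by a scalar of modulus $e^{\chi(a)}$, for a weight $\chi$ with $\chi(f)<0$. We write $L^0$ for the space of measurable functions modulo null sets, with the topology of local convergence in measure.

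**Step 1: passing to functions on $Q$.** Choose a linear complement $\mathfrak t$ of $\mathfrak s_{j-1}$ in $\mathfrak s_j$, and identify it with $Q$. The map $(s,t)\mapsto s\exp t$ from $S_{j-1}\times\mathfrak t$ to $S_j$ is polynomial, with polynomial inverse. By $(*)_{j-1}$, (4.1) and Fubini's theorem, for almost every $x$ each $g\in U_x$ satisfies
$$g(s\exp t)=\sum_{|\alpha|\le\ell}s^\alpha g_\alpha(t)\quad\text{a.e.},\qquad g_\alpha\in L^0(Q).\tag{4.2}$$

Right-invariant vector fields $Y\in\mathfrak s_{j-1}$ act on such functions coset by coset, and they commute with right translations. Taylor's formula gives
$$g_\alpha=\frac1{\alpha!}\sum_{|\alpha'|\le\ell-|\alpha|}\frac{(-s)^{\alpha'}}{\alpha'!}\,\partial_s^{\alpha+\alpha'}g .$$
Each $\partial_{s_i}$ is a combination of the fields $Y$ with polynomial coefficients. So there is a finite-dimensional space $\Pi$ of polynomials on $S_j$, independent of $x$, such that all the $g_\alpha$ lie in
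$$U_x'=\operatorname{span}\{\,\psi\cdot Y_1\cdots Y_i(g|_{S_j}):\ \psi\in\Pi,\ 0\le i\le\ell,\ Y_1,\dots,Y_i\in\mathfrak s_{j-1},\ g\in U_x\}.$$
We may take $\Pi$ invariant under $A$ and under right translations: use the span of the right translates of all polynomials up to a sufficiently large degree.

Regard $L^0(Q)$ as a closed subspace of $L^0(S_j)$, and put $W_x=U'_x\cap L^0(Q)$. This space is finite-dimensional and contains all the $g_\alpha$. For $a\in A$, and $h\in S_j$ with image $\bar h\in Q$, (4.1) gives almost everywhere
$$W_{ax}=W_x\circ\Phi_a^{-1},\qquad W_{hx}=\{w(\,\cdot+\bar h):w\in W_x\}.\tag{4.3}$$

**Step 2: $W_x$ is almost everywhere constant.** Metrize $L^0(Q)$ by
$$\operatorname{dist}(w,w')=\int\min(1,|w-w'|)\,d\nu,$$
where $\nu$ is a Gaussian probability measure. For $w\in L^0(Q)$, put $F_w(x)=\operatorname{dist}(w,W_x)$. The spaces $U_x'$ have finite measurable spanning sets, so the graph of $x\mapsto W_x$ is Borel over a conull set. By the measurable projection theorem, the bounded function $F_w$ is measurable.

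Let $\chi'\notin\mathbb R\chi$ be a weight. Choose $z\in\mathbb R^k$ with $\chi(z)=0>\chi'(z)$, and choose $b_n\in\mathbb Z^k$ at bounded distance from $nz$. The maps $\Phi_{b_n}|_Q$ lie in a compact subset of $GL(Q)$. Taking differences $b_{n'}-b_n$ with $n'\gg n$ along a convergent subsequence, we obtain $a_n\in A$ such that
$$\Theta_n:=\Phi_{a_n}|_Q\to\mathrm{Id},\qquad \Phi_{a_n}|_{\mathfrak g_{\chi'}}\to0 .$$
For the second limit, note that $a_n$ tends to infinity at bounded distance from the ray $\mathbb R_+z$. The exponential contraction therefore beats the polynomial growth of Jordan blocks.

By (4.3) and a change of variables, almost everywhere
$$|F_w(a_nx)-F_w(x)|\le\|(\Theta_n^{-1})_*\nu-\nu\|_{TV}+\operatorname{dist}(w\circ\Theta_n,w).$$
The right side does not depend on $x$ and tends to $0$. By Lemma 2.1, $F_w$ is invariant under $\exp\mathfrak g_{\chi'}$. By (H2), it is almost everywhere constant. Let $w$ run over a countable dense set. Since finite-dimensional subspaces are closed, $W_x$ equals a fixed space $W$ for almost every $x$.

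**Step 3: $W$ consists of polynomials.** By (4.3), $W$ is invariant under translations and under $\Phi_f$. Translations act continuously on $L^0(Q)$, and hence on $W$. Let $\mathbf w$ be the column vector formed by a basis of $W$. Then
$$\mathbf w(t+h)=\varpi(h)\mathbf w(t)\quad\text{for almost every }(t,h),$$
where $\varpi$ is a continuous matrix representation of $Q$. Fixing a typical $t$ shows that $W$ consists of exponential polynomials. Their complex frequencies form a finite set invariant under the transpose of the invertible contraction $\Phi_f|_Q$. So the only possible frequency is $0$.

Thus $W$ is a fixed finite-dimensional space of polynomials, and (4.2) gives $(*)_j$. $\square$

## 5. From almost every leaf to global smoothness

The next lemma is a variant of Journé's lemma that allows both exceptional leaves and bounds that blow up. Cubes have sides parallel to the axes.

**Lemma 5.1.** *Let $u$ be a Borel function on an open cube $I_0\subset\mathbb R^{d}=\mathbb R^{d_1}\times\mathbb R^{d_2}$, and let $b\ge0$. Suppose that for every $q\in\mathbb N$ and $\varepsilon>0$ there is $c$ with the following property. For every subcube $I=I_1\times I_2$ of side $\delta$, there are sets $G_i\subset I_i$ of relative measure at least $1-\varepsilon$ such that the slices*
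$$u(\cdot,z)|_{I_1}\ \ (z\in G_2),\qquad u(y,\cdot)|_{I_2}\ \ (y\in G_1)$$
*agree almost everywhere with functions of $C^q$ norm at most $c\delta^{-b}$.*

*Then $u$ agrees almost everywhere with a smooth function.*

*Proof.* Fix $q>b$. Implied constants may depend on $q$ but not on the cube.

**Approximation on most of a cube.** In the open unit cube of $\mathbb R^{d_1}$, choose points that are unisolvent for interpolation by polynomials of degree less than $q$. Choose small balls $O_1,\dots,O_p$ around them such that every choice of $y_i\in O_i$ is unisolvent, with Lagrange polynomials $L_i$ uniformly bounded on the cube. Fix
$$\varepsilon<\min\big(2^{-d-2},|O_1|,\dots,|O_p|\big).$$

Given $I$, rescale the $O_i$ into $I_1$. By Taylor's formula, each good slice of $u$ is almost everywhere within $O(\delta^{q-b})$ of a polynomial of degree less than $q$. By Fubini's theorem, almost every $(y_1,\dots,y_p)\in\prod O_i$ therefore satisfies
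$$u(y,z)=\sum_iL_i(y)\,u(y_i,z)+O(\delta^{q-b})\quad\text{for almost every }(y,z)\in I_1\times G_2 .$$
By the choice of $\varepsilon$, we can pick such a tuple with all $y_i\in G_1$. Replace each $u(y_i,\cdot)$ by its approximating polynomial. We obtain a polynomial $P_I$ of degree less than $2q$ with
$$|u-P_I|=O(\delta^{q-b})\quad\text{on a subset of $I$ of relative measure at least }1-\varepsilon.\tag{5.1}$$

**Approximation on the whole cube.** Let $I'$ be a dyadic child of $I$. Since $\varepsilon<2^{-d-2}$, the estimates (5.1) for $I$ and $I'$ hold together on at least half of $I'$. By the Remez inequality, a polynomial of bounded degree that is at most $\tau$ in absolute value on half of a cube is $O(\tau)$ on the whole cube. Hence
$$\sup_{I'}|P_I-P_{I'}|=O(\delta^{q-b}).$$

So the piecewise polynomials attached to the successive dyadic subdivisions of $I$ converge uniformly to a function $u_\infty$, with $|u_\infty-P_I|=O(\delta^{q-b})$. For each $\tau>0$, (5.1) shows that $\{|u-u_\infty|>\tau\}$ has relative measure at most $\varepsilon$ in all sufficiently small dyadic cubes. By the Lebesgue density theorem this set is null. Thus, for every subcube,
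$$\|u-P_I\|_{L^\infty(I)}=O(\delta^{q-b}).\tag{5.2}$$

**Smoothness.** Take $\psi\in C_c^\infty(\mathbb R^d)$ with integral $1$ and vanishing moments of orders $1,\dots,2q$, and put $\psi_\delta=\delta^{-d}\psi(\cdot/\delta)$. Convolution with $\psi_\delta-\psi_{\delta/2}$ annihilates the polynomials $P_I$. By (5.2), the derivatives of order $i$ of $u*\psi_\delta-u*\psi_{\delta/2}$ are $O(\delta^{q-b-i})$ on compact subsets of $I_0$. Summing over dyadic $\delta$ shows that $u$ has a $C^i$ representative for every $i<q-b$. Since $q$ is arbitrary, the lemma follows. $\square$

### Proof of Theorem C

Take $u$ strictly invariant, as in §4, and fix $q$. Let $N_R(x)$ be the norm $\|\cdot\|_{q,R}$ of the smooth representative of $s\mapsto u(sx)$, and let $N_R(x)=\infty$ if there is none. These are Borel functions. By Proposition 4.1 they are finite almost everywhere.

Rescale the norms on $\mathfrak c$, $\mathfrak s$ and $\mathfrak s^+$ so that, for every $y\in X$, the maps
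$$(Z,s,v)\mapsto\exp(Z)\,s\,v\,y,\qquad (Z,s,v)\mapsto v\exp(Z)\,s\,y$$
embed the product of the unit balls in $X$, with bounds uniform in $y$.

We need two inequalities, valid at every point. First, (3.1) gives
$$N_1(x)\le c_1K^nN_1(f^nx).\tag{5.3}$$
Second, there are $R$ and $c_2$ such that
$$N_1(x)\le c_2N_R(\exp(Z)sx)\qquad(|Z|\le1,\ s\in B_1).\tag{5.4}$$
To see (5.4), put $x'=\exp(Z)sx$. Invariance under $C$ gives
$$u(s'x)=M(\exp(-Z),s''x')\,u(s''x'),\qquad s''=\operatorname{Ad}(\exp Z)(s's^{-1}).$$
The maps $s'\mapsto s''$ form a compact family of diffeomorphisms of $S$, and (5.4) follows.

**Step 1: unit unstable balls.** Suppose $N_1(vy)>\lambda$. By (5.4), $N_R>\lambda/c_2$ on the whole plaque $\{\exp(Z)svy\}$. By Fubini's theorem, for *every* $y\in X$,
$$\frac{|\{v\in B_1^+:N_1(vy)>\lambda\}|}{|B_1^+|}\le c\,m\{N_R>\lambda/c_2\}=:\eta(\lambda).\tag{5.5}$$
Here $\eta(\lambda)\to0$ as $\lambda\to\infty$.

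**Step 2: small unstable balls.** Given $0<\delta\le1$, let $n\ge0$ be minimal with $\theta^n\le\delta$. Then
$$K^n\le K\delta^{-b},\qquad\text{where } b=\frac{\log K}{\log(1/\theta)}.$$
The number $b$ does not depend on $q$. Put
$$\Delta=\Phi_f^{-n}(B_1^+)\subset B_\delta^+,\qquad \mathcal B_y=\{v\in S^+:N_1(vy)>c_1K^n\lambda\}.$$
Apply (5.3), and then (5.5) at the point $f^n(wy)$. This gives
$$|\mathcal B_y\cap\Delta w|\le\eta(\lambda)|\Delta|\quad\text{for every }w\in S^+.$$
Integrate over $w\in B_\delta^+B_\delta^+$. For each $v\in B_\delta^+$, the set $\{w:v\in\Delta w\}=\Delta^{-1}v$ lies in this domain and has measure $|\Delta|$. Therefore
$$|\mathcal B_y\cap B_\delta^+|\le\eta(\lambda)\,|B_\delta^+B_\delta^+|\le c\,\eta(\lambda)\,\delta^{\dim S^+}.$$

**Step 3: small balls in $X$.** Integrate the last estimate over $y=\exp(Z)sx_1$ with $|Z|,|s|\le\delta$, and take $\lambda$ large. We find that for each $\varepsilon>0$ there is $c=c(q,\varepsilon)$ such that
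$$m\{x\in B(x_1,\delta):N_1(x)>c\,\delta^{-b}\}\le\varepsilon\,\delta^{\dim X}\tag{5.6}$$
for all $x_1\in X$ and $\delta\le\delta_0$. Here $\delta_0$ depends only on the geometry of $X$. Replacing $f$ by $f^{-1}$ gives the same estimate for the norms along $S^+$.

**Step 4: conclusion.** The smooth foliations tangent to $\mathfrak c\oplus\mathfrak s$ and to $\mathfrak s^+$ are transverse and have complementary dimensions. Near any point, choose a small smooth chart in which they are the horizontal and vertical foliations.

We have $u(\exp(Z)sx)=M(\exp Z,sx)u(sx)$. So on the horizontal slice through $x$, the section $u$ agrees almost everywhere with a function of $C^q$ norm $O(N_1(x))$. A single point with $N_1(x)\le c\delta^{-b}$ thus makes its whole slice good. By (5.6), the proportion of bad horizontal slices in a cube of side $\delta$ is $O(\varepsilon)$. The same holds for vertical slices.

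Lemma 5.1 now applies to each coordinate of $u$. $\square$

## 6. Proof of Theorem B

The Oseledets projections for $f$ on any vector bundle extension $E$ are $\Sigma$-invariant sections of $\operatorname{End}E$, because $\Sigma$ commutes with $f$. By Theorem C, **the splitting $E=\bigoplus E_t$ is smooth**. By continuity, (O) then holds at every point.

We regard $\mathfrak g$ as the Lie algebra of vector fields on $X$ that generate the action of $G$. Then $TX=X\times\mathfrak g$, and its Oseledets spaces are
$$\mathfrak g^t=\bigoplus_{\chi(f)=t}\mathfrak g_\chi,\qquad \mathfrak g^0=\mathfrak c.$$

Consider the exact sequence of vector bundle extensions
$$0\to\mathbf h\to\mathbf a\to TX\to0,\qquad \mathbf a=TP/H,\quad\mathbf h=P\times_H\mathfrak h .$$
Sections of $\mathbf a$ are the $H$-invariant vector fields on $P$, and sections of $\mathbf h$ are the vertical ones. On $\mathbf h$ the bracket is pointwise, and $[\mathbf h_\lambda,\mathbf h_{\lambda'}]\subset\mathbf h_{\lambda+\lambda'}$ by (O).

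The identity component $H^0$ acts trivially on the kernel and the cokernel of $\operatorname{ad}:\mathfrak h\to\operatorname{Der}\mathfrak h$. Since $H/H^0$ is finite, the two associated bundles have invariant metrics, so their only exponent is $0$. Hence
$$\operatorname{ad}:\mathbf h_t\to(\operatorname{Der}\mathbf h)_t\quad\text{is an isomorphism for }t\ne0.\tag{6.1}$$

### The connection

Fix $t\neq0$. Let $\xi$ be a section of $\mathbf a_t$ and $\zeta$ a section of $\mathbf h_\lambda$. For $\lambda'\ne\lambda$, the $\mathbf h_{\lambda'}$-component of $[\xi,\zeta]$ is $C^\infty(X)$-linear in both arguments. By (O), it vanishes unless $\lambda'=\lambda+t$. Denote the $\mathbf h_{\lambda+t}$-component by $D(\xi)\zeta$. This defines a smooth equivariant bundle map $D:\mathbf a_t\to\operatorname{End}\mathbf h$.

For sections $\zeta$ of $\mathbf h_\lambda$ and $\zeta'$ of $\mathbf h_{\lambda'}$, project the Jacobi identity for $\xi,\zeta,\zeta'$ to $\mathbf h_{\lambda+\lambda'+t}$. The result says that $D(\xi)$ is a derivation. So $D$ maps $\mathbf a_t$ to $(\operatorname{Der}\mathbf h)_t$, and its restriction to $\mathbf h_t$ is $\operatorname{ad}$. By (6.1), $\ker D$ is a smooth invariant complement to $\mathbf h_t$ in $\mathbf a_t$.

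For $Y\in\mathfrak g^t$ with $t\neq0$, let $\widehat Y$ be the lift of $Y$ to $\ker D$. For $Y\in\mathfrak c$, let $\widehat Y$ be the corresponding generator of the action of $C$ on $P$. Extend linearly. This defines a smooth connection with two properties:
$$a_*\widehat Y=\widehat{\Phi_aY}\quad(a\in\Sigma),\tag{6.2}$$
$$[\widehat Y,\,\cdot\,]\ \text{ preserves the sections of each }\mathbf h_\lambda.\tag{6.3}$$
For $Y\in\mathfrak c$, property (6.3) holds because $C$ preserves the splitting.

### The curvature

Put $\Omega(Y,Z)=[\widehat Y,\widehat Z]-\widehat{[Y,Z]}$. Differentiating (6.2) along $C$ gives $\Omega(Y,\cdot)=0$ for $Y\in\mathfrak c$.

For $Y\in\mathfrak g^t$ and $Z\in\mathfrak g^{t'}$, (O) shows that $\Omega(Y,Z)$ is a section of $\mathbf h_{t+t'}$. So $\operatorname{ad}\Omega(Y,Z)$ shifts the grading by $t+t'$. By (6.3), it also preserves the grading. If $t+t'\ne0$, it must vanish, and (6.1) gives $\Omega(Y,Z)=0$.

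Thus only pairs $Y\in\mathfrak g^t$, $Z\in\mathfrak g^{-t}$ with $t\ne0$ contribute to $\Omega$. In particular, if there are no opposite weights, the choice of $f$ gives $\Omega=0$.

In general, let $\mathfrak r$ be the real span of the fields $\Omega(Y,Z)$. It is a finite-dimensional space of sections of $\mathbf h_0$. Let $Y\in\mathfrak g^t$, $Z\in\mathfrak g^{-t}$ and $Y'\in\mathfrak g^{t'}$.

- If $t'\neq0$, then $[\widehat{Y'},\Omega(Y,Z)]$ lies in $\mathbf h_0$ by (6.3). It also lies in $\mathbf h_{t'}$, by (O) applied to this trilinear bundle map on $X\times\mathfrak g$. So it is zero.
- If $t'=0$, differentiating the $C$-equivariance of $\Omega$ gives
$$[\widehat{Y'},\Omega(Y,Z)]=\Omega([Y',Y],Z)+\Omega(Y,[Y',Z])\in\mathfrak r.$$

So all the lifts normalize $\mathfrak r$. Since $\mathfrak r$ lies in the Lie algebra they generate, also $[\mathfrak r,\mathfrak r]\subset\mathfrak r$. Hence
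$$\widehat{\mathfrak g}=\{\widehat Y:Y\in\mathfrak g\}\oplus\mathfrak r$$
is a finite-dimensional Lie algebra. It is normalized by $\Sigma$ and maps onto $\mathfrak g$ with kernel $\mathfrak r$.

Its elements are complete vector fields, because they are $H$-invariant and $X$ is compact. By the Lie–Palais theorem [Pa], a finite-dimensional Lie algebra of complete vector fields integrates to an action of the corresponding simply connected group. This is the required action of $\widehat G$. If $\Omega=0$, then $\widehat G=G$.

In case (W), let $\mathfrak g'\subset\widehat{\mathfrak g}$ be generated by the $\widehat Y$ with $Y\in\mathfrak s\oplus\mathfrak s^+$. It maps onto $\mathfrak g$, since $G$ has no compact factors. The kernel lies in $\mathfrak r$, so it commutes with the generators and is central. By the Levi decomposition, $[\mathfrak g',\mathfrak g']$ maps isomorphically onto $\mathfrak g$. This subalgebra is normalized by $\Sigma$ and integrates to the required action of $G$. $\square$

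## 7. Proof of Theorem A

Apply Theorem B to $P=X\times H$ with $a(x,h)=(ax,\beta(a,x)h)$. In case (W), $\Sigma$ acts through the multiplication map $A\times C\to C$. Put $p_0=(e\Gamma,e)$.

Whenever $\widehat G=G$, we have $a(gp)=\Phi_a(g)a(p)$ on $P$. In that case define $T$ and $\mu$ by
$$gp_0=(g\Gamma,T(g)),\qquad \gamma p_0=p_0\,\mu(\gamma)\quad(\gamma\in\Gamma).\tag{7.1}$$
Then $\mu$ is a homomorphism and $T(g\gamma)=T(g)\mu(\gamma)$.

### Case (W)

Let $\bar a\in G$ be the image of $a\in C$, and define $\rho$ by $a(p_0)=\bar ap_0\,\rho(a)$. Since $\Phi_a$ is conjugation by $\bar a$,
$$a(gp_0)=\bar ag\,p_0\,\rho(a).$$
This identity shows that $\rho$ is a homomorphism. Taking $g\in\Gamma$ shows that $\rho$ commutes with $\mu$. The $H$-coordinate of the identity reads $\beta(a,g\Gamma)T(g)=T(\bar ag)\rho(a)$, as required.

### Case (N)

For $g=\exp Y$, let $T(g)$ be the $H$-coordinate of the image of $p_0$ under the time-one map of $\widehat Y$. Since $a(p_0)=p_0\,\beta(a,x_0)$, property (6.2) gives
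$$\beta(a,g\Gamma)T(g)=T(\Phi_ag)\beta(a,x_0).$$
This proves the first assertion.

Now suppose there are no opposite weights. Then $T$ is the map in (7.1), and
$$\mu(\Phi_a\gamma)=\beta(a,x_0)\,\mu(\gamma)\,\beta(a,x_0)^{-1}.\tag{7.2}$$
So $\Gamma'=\ker\mu$ is $A$-invariant, and $T$ descends to $G/\Gamma'$. It remains to show that $\mu(\Gamma)$ is finite. We use the following observation twice.

**(F)** *Let $\Gamma_1\subset\Gamma$ be a $\Phi_f$-invariant subgroup of finite index. A homomorphism from $\Gamma_1$ to an abelian group has finite image if it is invariant under $\Phi_f^n$ for some $n\geq1$.*

Indeed, $\Phi_f^n-1$ is invertible on $\Gamma_1^{ab}\otimes\mathbb R=\mathfrak g/[\mathfrak g,\mathfrak g]$, so it has finite cokernel on $\Gamma_1^{ab}$.

Identify the fiber of $\mathbf h$ at $x_0$ with $\mathfrak h$ using $p_0$. On this fiber, $\Gamma$ acts by $\varrho=\operatorname{Ad}\circ\mu$, and $f$ acts by $\Lambda=\operatorname{Ad}\beta(f,x_0)$. By (6.3), the action of $G$ on $\mathbf h$ preserves each $\mathbf h_\lambda$.

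**Step 1: $\varrho$ is virtually unipotent.** The Zariski closure of $\varrho(\Gamma)$ in $GL(\mathfrak h\otimes\mathbb C)$ is nilpotent. Its identity component is therefore a product $L_s\times L_u$ of a torus and a unipotent group. Let $\Gamma_0$ be the preimage of this component. It has finite index and is $\Phi_f$-invariant.

By (7.2), $\Lambda$ normalizes the torus $L_s$, so some power of $\Lambda$ centralizes it. By (F), the projection $\Gamma_0\to L_s$ has finite image. That image is Zariski dense, so $L_s$ is trivial.

**Step 2: $\varrho$ is trivial on $\Gamma_0$.** By Malcev's theorem [R, Ch. II], the unipotent representation $\varrho|_{\Gamma_0}$ extends uniquely to a unipotent representation $\bar\varrho$ of $G$. It takes values in $L_u$, so it preserves the grading of the fiber. By uniqueness, $\bar\varrho\circ\Phi_f=\Lambda\bar\varrho\Lambda^{-1}$.

Let $\mathfrak z\subset\mathfrak g$ be the preimage of the center of $d\bar\varrho(\mathfrak g)$. It is $\Phi_f$-invariant. Using the action of $G$ on $\mathbf h$, define
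$$(G/\Gamma_0)\times\mathfrak z\to\bigoplus_\lambda\operatorname{End}\mathbf h_\lambda,\qquad(g\Gamma_0,Y)\mapsto g\circ d\bar\varrho(Y)\circ g^{-1}.$$
This map is well defined because $d\bar\varrho(Y)$ commutes with $\varrho(\Gamma_0)$. It is continuous and $f$-equivariant. All exponents of its source are nonzero, whereas the only exponent of its target is zero. By (O), applied on the finite cover $G/\Gamma_0$, the map vanishes.

Thus the nilpotent Lie algebra $d\bar\varrho(\mathfrak g)$ has trivial center, and so it is zero.

**Step 3: $\mu$ has finite image.** The subgroup $\Gamma_1=\Gamma_0\cap\mu^{-1}(H^0)$ has finite index and is $\Phi_f$-invariant. By Step 2, $\mu(\Gamma_1)$ lies in the center of $H^0$. Choose $n\ge1$ with $\beta(f,x_0)^n\in H^0$. By (7.2), $\mu\circ\Phi_f^n=\mu$ on $\Gamma_1$. By (F), $\mu(\Gamma_1)$ is finite, and hence so is $\mu(\Gamma)$. $\square$

## References

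[AGH] L. Auslander, L. Green, F. Hahn, *Flows on Homogeneous Spaces*, Ann. of Math. Studies 53, 1963.

[Bu] C. Butler, Measurable rigidity of the cohomological equation for linear cocycles over hyperbolic systems, *Israel J. Math.* 227 (2018).

[DX] D. Damjanović, D. Xu, Diffeomorphism group valued cocycles over higher-rank abelian Anosov actions, *Ergodic Theory Dynam. Systems* 40 (2020); arXiv:1705.09857.

[GK] M. Guysinsky, A. Katok, Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations, *Math. Res. Lett.* 5 (1998).

[J] J.-L. Journé, A regularity lemma for functions of several variables, *Rev. Mat. Iberoamericana* 4 (1988).

[KN] A. Katok, V. Niţică, Rigidity of higher rank abelian cocycles with values in diffeomorphism groups, *Geom. Dedicata* 124 (2007), 109–131.

[KNT] A. Katok, V. Niţică, A. Török, Non-abelian cohomology of abelian Anosov actions, *Ergodic Theory Dynam. Systems* 20 (2000), 259–288.

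[KS1] A. Katok, R. Spatzier, First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity, *Publ. Math. IHÉS* 79 (1994), 131–156.

[KS2] A. Katok, R. Spatzier, Invariant measures for higher-rank hyperbolic abelian actions, *Ergodic Theory Dynam. Systems* 16 (1996).

[LM] H. Lee, A. Maldonado, On the classification of volume-preserving Anosov actions by higher-rank lattices, arXiv:2611.36597.

[M] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[NT] V. Niţică, A. Török, Cocycles over abelian TNS actions, *Geom. Dedicata* 102 (2003).

[Pa] R. Palais, *A Global Formulation of the Lie Theory of Transformation Groups*, Mem. Amer. Math. Soc. 22, 1957.

[PW] M. Pollicott, C. Walkden, Livšic theorems for connected Lie groups, *Trans. Amer. Math. Soc.* 353 (2001), 2879–2895.

[R] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

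[RW] F. Rodriguez Hertz, Z. Wang, Global rigidity of higher rank abelian Anosov algebraic actions, *Invent. Math.* 198 (2014).

[S] V. Sadovskaya, Boundedness and invariant metrics for diffeomorphism cocycles over hyperbolic systems, *Geom. Dedicata* 202 (2019).
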